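# Global stability of shocks of arbitrary strength for the barotropic Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every viscous shock of the one-dimensional barotropic Navier–Stokes system is stable under arbitrarily large perturbations, uniformly in time and in the viscosity. The same holds for every Riemann solution without vacuum. It follows that each such Riemann solution is the unique inviscid limit for its data, and that solutions with arbitrary data converge, as $t\to\infty$, to the corresponding shifted wave pattern. No smallness is assumed, and constant viscosity is included. The proof rests on an exact Lyapunov identity in which each pressure level of the shock has its own shift.

## 1. Introduction

We study, in Lagrangian coordinates on $\mathbb R$,
$$v_t-u_x=0,\qquad u_t+p_x=\nu\,(v^{-1-\alpha}u_x)_x,\qquad p=v^{-\gamma},\tag{1.1}$$
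with
$$\nu>0,\qquad \gamma\ge1,\qquad 0\le\alpha\le\gamma .$$
This range contains constant viscosity ($\alpha=0$), viscous shallow water ($\gamma=2$, $\alpha=1$), and the model $\alpha=\gamma$ of [BC].

Two classical questions concern data with different limits at $\pm\infty$. Does the solution approach the wave pattern of the Riemann problem as $t\to\infty$? Is that pattern stable uniformly as $\nu\to0$?

### Previous results

Rarefaction waves are globally stable [MN2]. When a shock is present, all stability results known to me require either the shock or the perturbation to be small.

* **Large shocks, small perturbations.** After Matsumura–Nishihara [MN1], stability at arbitrary amplitude under small zero-mass perturbations was proved in [MW, VY, HH]. Mascia–Zumbrun [MZ] deduce stability under small localized perturbations from spectral stability.
* **Small shocks, large perturbations.** Kang–Vasseur [KV1, KV2] proved contraction of a weighted relative entropy up to a shift ("$a$-contraction") for $\gamma>1$ and $\gamma-1\le\alpha\le\gamma$. They deduced uniqueness and stability of small shocks among inviscid limits. See [EEKO] for $\gamma=1$ and [CKV] for small BV solutions.
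* **Large-time behaviour.** Kang–Vasseur–Wang [KVW] treat small perturbations of a weak shock and a weak rarefaction. Zhang–Zhao [ZZ] recently allowed large data for $\alpha=0$, for shocks weaker than a threshold that depends on the data.
* **Inviscid limits with large shocks.** Particular convergent families are constructed in [GMWZ] under a spectral condition, and compactness is proved in [CP]. The inviscid stability theory for large shocks ([KV0], with the traces of [T]) applies to bounded entropy solutions. Navier–Stokes limits are not known to be bounded.

Blochas–Cheng [BC] found an obstruction to removing the smallness in [KV1]: for a weight of any fixed shape, $a$-contraction fails for strong shocks. For large shocks of the scalar fluxes $u^q$, $2\le q\le4$, it was later recovered under small perturbations [VWZ].

We remove both smallness assumptions at once.

### Setting

Write $U=(v,u)$. Fix end states $U_\pm$ with $v_\pm>0$. We consider all data with
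$$\inf v_0>0,\qquad U_0-U_\pm\in L^2(\mathbb R_\pm),\qquad \partial_xU_0\in H^2(\mathbb R).\tag{1.2}$$

We use the standard local theory (see e.g. [CDNP, KV3]). There is a unique solution on a maximal interval $[0,T_*)$ such that, for every $T<T_*$, we have $U-U_0\in C([0,T];H^3)$, $u_x\in L^2(0,T;H^3)$ and $\inf v>0$. If $T_*<\infty$, then $v$ or $1/v$ is unbounded. Theorem 3 shows that $T_*=\infty$.

Let $R(t,x)$ be the entropy solution of the Riemann problem with data $U_\pm$ for $\nu=0$. **We assume only that $R$ contains no vacuum.** It consists of a 1-wave in $x<0$, a middle state $U_m$, and a 2-wave in $x>0$. A wave of zero strength counts as a rarefaction.

Define the effective velocity and the relative entropy by
$$h=u-\nu v^{-1-\alpha}v_x,\qquad W=(v,h),\qquad \eta(W|\bar W)=\tfrac12(h-\bar h)^2+Q(v|\bar v),$$
where $Q'(v)=-v^{-\gamma}$ and $Q(v|\bar v)=Q(v)-Q(\bar v)-Q'(\bar v)(v-\bar v)$. This is the quantity used in [KV1, KV2, BC]. Put
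$$n=1+\alpha/\gamma\in[1,2].$$

For a shock of speed $\sigma$, let $z_*$ be the mean of its two end pressures. Let $\tilde U$ be its viscous profile for $\nu=1$, normalized to have pressure $z_*$ at the origin, and let $\tilde W$ be the same profile in the variables $(v,h)$. The shock position will be given by
$$\dot X(t)=\sigma\Big(\frac{p(t,X(t))}{z_*}\Big)^{n}.\tag{1.3}$$

### Results

In Theorems 1 and 2, $C$ depends only on $\gamma,\alpha,U_\pm$. It does not depend on $t$, $\nu$ or the data.

**Theorem 1 (a shock of any strength).** *Suppose $R$ is a single shock. Let $X$ solve (1.3) with $X(0)=0$, and let $E_0=\int\eta\big(W(0,x)\,|\,\tilde W(x/\nu)\big)dx$. Then for all $t\ge0$,*
$$\int_{\mathbb R}\eta\Big(W(t,x)\,\Big|\,\tilde W\Big(\frac{x-X(t)}\nu\Big)\Big)dx\le CE_0,\qquad |X(t)-\sigma t|\le C\big(E_0+\sqrt{(t+\nu)E_0}\big).$$

For general $R$, set $\mathbf U=\mathbf U_1+\mathbf U_2-U_m$. If the $i$-wave is a rarefaction, $\mathbf U_i$ is that centred rarefaction. If it is a shock, then $\mathbf U_i=\tilde U_i((x-X_i(t))/\nu)$, where $X_i$ solves (1.3) for that shock with $X_i(0)=(-1)^i\nu$.

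**Theorem 2 (any Riemann solution; inviscid limit).** *Let $E_0=\nu+\int\eta(W(0,x)|R(0,x))\,dx$. Then for all $t\ge0$,*
$$\int_{\mathbb R}\eta(W|\mathbf U)\,dx\le CE_0,\qquad \sum_{\rm shocks}|X_i(t)-\sigma_it|+\int_{\mathbb R}\eta(W|R)\,dx\le C\big(E_0+\sqrt{tE_0}\big).$$
*Along any family of solutions with $\nu\to0$ and $E_0$ bounded, $u-h\to0$ in distributions and locally in measure. If $E_0\to0$, the whole family $(v,u)$ converges to $R$ in both senses.*

**Theorem 3 (large-time behaviour).** *For all data (1.2) the solution is global, $v$ and $1/v$ are bounded on $[0,\infty)\times\mathbb R$, and*
$$\lim_{t\to\infty}\ \sup_{x\in\mathbb R}|U(t,x)-\mathbf U(t,x)|=0.$$
*For each shock, $\dot X_i(t)\to\sigma_i$ and $X_i(t)-\sigma_it=o(\sqrt t)$.*

### The idea

The effective velocity goes back to Shelukhin and Bresch–Desjardins [BD]. Its combination with a weight and a shift is due to Kang–Vasseur, who translate the profile rigidly.

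Here every pressure level $z$ moves separately, at speed $\sigma(p/z)^n$, and the weight is the reciprocal of the deformed pressure profile. The bad viscous term is then cancelled exactly by the time derivative of an entropy that measures the deformation. What remains has a sign pointwise, so no Poincaré inequality or expansion in the amplitude is needed. The obstruction of [BC] concerns rigid profiles and does not apply.

## 2. Preliminaries

The scaling $(t,x)\mapsto(t/\nu,x/\nu)$ reduces (1.1) to $\nu=1$ and divides $E_0$ and the shifts by $\nu$. We take $\nu=1$ unless stated otherwise, and work on $[0,T_*)$. The reflection $(x,u)\mapsto(-x,-u)$ exchanges the two wave families. Adding a constant to all velocities changes nothing.

Set
$$V(z)=z^{-1/\gamma},\qquad \kappa(z)=\frac{z^{n-2}}\gamma,\qquad K(z)=\int_1^z\kappa,\qquad b=v^{-1-\alpha}.$$
Then $K(p)_x=-bv_x$ and $K(p)_t=-bu_x$, so
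$$h=u+K(p)_x,\qquad v_t=u_x,\qquad h_t=-p_x.\tag{2.1}$$
Since $1\le n\le2$ and $\gamma\ge1$, the function $\kappa$ is nonincreasing, $K(+\infty)=+\infty$, and
$$|K(p)|\le C(1+p^{n/2}+v),\qquad b\le1+p^n.\tag{2.2}$$

Let reference states range over a fixed compact subset of $(0,\infty)\times\mathbb R$. For $v$ in a compact set, $Q(v|\bar v)$ is comparable to $(v-\bar v)^2$. For $v$ near $0$ or $\infty$, it is comparable to $Q(v|1)$, tends to infinity, and dominates $c(1+v)$. Hence, for all $W$,
$$\eta(W|\bar W)\le C\big(\eta(W|\bar W')+|\bar W-\bar W'|^2\big).\tag{2.3}$$
We also use $\|q\|_\infty^2\le2\|q\|_2\|q_x\|_2$ on lines and half-lines.

## 3. The Lyapunov identity

Consider a 2-shock from $U_m$ to $U_+$. Its speed $\sigma$ is positive and its pressures satisfy $p_+<p_m$. Let $I=[p_+,p_m]$. By the Rankine–Hugoniot conditions we may normalize velocities so that $u_+=p_+/\sigma$ and $u_m=p_m/\sigma$.

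Integrating (2.1) for the profile gives
$$\tilde h=\frac{\tilde p}\sigma,\qquad K(\tilde p)'=-g(\tilde p),\qquad g(z)=\sigma\big(v_+-V(z)\big)-\frac{z-p_+}\sigma .$$
The function $g$ is strictly concave and vanishes at both ends of $I$. Thus
$$g(z)\ge c\operatorname{dist}(z,\partial I),\qquad g'=\frac{M-1}\sigma,\quad\text{where } M(z)=\sigma^2|V'(z)|.\tag{3.1}$$
The inverse function $Y$ of $\tilde p$ satisfies $Y(z_*)=0$ and $-Y'=\tilde\ell:=\kappa/g$.

**The moving levels.** Take any $\Phi_0\in C^1(I)$ with $\Phi_0'<0$. For each $z\in I$ solve
$$\partial_t\Phi(t,z)=\sigma\Big(\frac{p(t,\Phi(t,z))}z\Big)^n,\qquad \Phi(0,z)=\Phi_0(z).\tag{3.2}$$
On compact time intervals, $p$ is $C^1$ and $p$, $1/p$, $p_x$ are bounded. So $\Phi$ exists and is $C^1$. The function $\ell=-\partial_z\Phi$ solves
$$\ell_t=n\sigma\Big(\frac pz\Big)^n\Big(\frac{p_x}p\,\ell+\frac1z\Big),$$
and therefore stays positive. In particular, the levels never cross.

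Let $P(t,\cdot)$ be the inverse of $\Phi(t,\cdot)$, extended by $p_m$ on the left and by $p_+$ on the right. It is locally Lipschitz in $(t,x)$ and nonincreasing in $x$. Define
$$\bar W=\Big(V(P),\frac P\sigma\Big),\qquad \xi=\frac pP,\qquad \chi=\frac{\sigma h}P,\qquad f=\frac{\xi^n-1}n.$$
In integrals over $I$, these are evaluated at $x=\Phi(t,z)$. There $dz=|P_x|\,dx$ and $\partial_x=-\ell^{-1}\partial_z$. Equation (3.2) gives
$$P_t=-\sigma\xi^nP_x,\qquad \ell_t=-n\sigma\,\partial_zf.\tag{3.3}$$

Fix $x_0\in[-\infty,\Phi_0(p_m)]$, where $x_0=-\infty$ is allowed if $U_-=U_m$. All levels move to the right, so $P=p_m$ on $x\le x_0$ at all times. With $\psi(r)=r-1-\log r\ge0$, define
$$\mathcal L=\int_{x_0}^\infty\frac{\eta(W|\bar W)}P\,dx+\Psi,\qquad \Psi=\frac1{n\sigma}\int_I\kappa\,\psi(\ell/\tilde\ell)\,dz.$$
The term $\Psi$ is finite because $\log g$ is integrable on $I$.

**Proposition 4.** *Let $F=(p-p_m)(u-u_m)/p_m$, evaluated at $x_0$, with $F=0$ if $x_0=-\infty$. Then*
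$$\frac{d\mathcal L}{dt}+\mathcal D=F,\qquad \mathcal D=\int_{x_0}^\infty\kappa(p)P\,\xi_x^2\,dx+\frac1\sigma\int_IN\,dz,\tag{3.4}$$
*where, with $\theta=2/n-1\in[0,1]$,*
$$N=\frac{\xi^n}2\big(\chi-\xi^{1-n}\big)^2+\frac12\big(\theta\xi^n+1-\theta-\xi^{n\theta}\big)+M\xi^n\int_1^\xi\big(s^{-1/\gamma}-s^{-n-1}\big)ds.\tag{3.5}$$
*Each of the three terms of $N$ is nonnegative, and*
$$\int_I|f|\,dz\le C\big(\mathcal D+\sqrt{\mathcal D}\big).\tag{3.6}$$

*Proof.* The derivative of $\mathcal L$ has three parts.

*Variation of $W$.* We have $\nabla_W\eta=(P-p,\ h-P/\sigma)$. By (2.1) and $p_x=P\xi_x+\xi P_x$,
$$\begin{aligned}\frac{\nabla_W\eta\cdot W_t}P&=(1-\xi)u_x-\Big(\frac hP-\frac1\sigma\Big)p_x\\&=-\partial_x\Big[(\xi-1)\Big(u-\frac P\sigma\Big)\Big]-\xi_xK(p)_x-\frac{\xi\chi-1}\sigma P_x.\end{aligned}$$
Since $\kappa(p)=\kappa(P)\xi^{n-2}$,
$$\xi_xK(p)_x=\kappa(p)P\xi_x^2+\kappa(P)P_xf_x.$$
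The first part is therefore
$$F-\int_{x_0}^\infty\kappa(p)P\xi_x^2\,dx-\int_I\frac\kappa\ell\,\partial_zf\,dz+\frac1\sigma\int_I(\xi\chi-1)\,dz.\tag{3.7}$$

*Variation of $P$.* Expanding the relative entropy,
$$\frac{\eta(W|\bar W)}P=\frac{h^2/2+Q(v)-Q(V(P))}P+\frac P{2\sigma^2}-V(P)+v-\frac h\sigma.$$
Let $A(\xi)=\int_1^\xi s^{-1/\gamma}ds$. Then
$$Q(v)-Q(V(P))=\int_P^pz|V'(z)|\,dz=P^2|V'(P)|A(\xi).$$
Using $Q'(V(P))=-P$, we obtain, at fixed $W$,
$$\partial_P\frac{\eta(W|\bar W)}P=-\frac{h^2/2+Q(v)-Q(V(P))}{P^2}+\frac1{2\sigma^2}=-\frac1{\sigma^2}\Big(\frac{\chi^2-1}2+MA(\xi)\Big).$$
By (3.3), the second part is
$$-\frac1\sigma\int_I\xi^n\Big(\frac{\chi^2-1}2+MA(\xi)\Big)dz.\tag{3.8}$$

*Variation of $\Psi$.* By (3.3), (3.1) and $g|_{\partial I}=0$,
$$\frac{d\Psi}{dt}=-\int_I\Big(g-\frac\kappa\ell\Big)\partial_zf\,dz=\int_I\frac\kappa\ell\,\partial_zf\,dz+\frac1\sigma\int_I(M-1)f\,dz.\tag{3.9}$$

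Add (3.7)–(3.9). The terms containing $\partial_zf$ cancel, and we get (3.4) with
$$N=\frac{\xi^n\chi^2}2-\xi\chi+1+f-\frac{\xi^n}2+M\big(\xi^nA(\xi)-f\big).$$
Completing the square in $\chi$ and using $f=\xi^n\int_1^\xi s^{-n-1}ds$ gives (3.5).

The second term of (3.5) is nonnegative because $r\mapsto r^\theta$ is concave. In the third term the integrand has the sign of $s-1$, so the term is positive for $\xi\ne1$. After division by $M$, it has second derivative $n+1-1/\gamma>0$ at $\xi=1$, tends to $1/n$ as $\xi\to0$, and is at least $c\xi^n$ for $\xi\ge2$. Hence $N\ge c\min(f^2,|f|)$, which gives (3.6). ∎

## 4. Proof of Theorem 1

The middle level $X(t)=\Phi(t,z_*)$ solves (1.3). We show that $\Psi$ controls the distance from $P$ to the rigid profile $P_*=\tilde p(\cdot-X(t))$.

**Lemma 5.** *We have $\|P-P_*\|_{L^2(\mathbb R)}^2\le C\Psi$, and*
$$|X(t)-X(0)-\sigma t|\le C\max_{s\in\{0,t\}}\big(\Psi+\sqrt\Psi\big)(s)+C\int_0^t\big(\mathcal D+\sqrt{\mathcal D}\big)ds.\tag{4.1}$$

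*Proof.* Let $\delta=\int_I|\ell/\tilde\ell-1|\,dz$. Since $|r-1|\le C(\psi(r)+\sqrt{\psi(r)})$, we have $\delta\le C(\Psi+\sqrt\Psi)$.

The function $d(z)=\Phi(t,z)-X(t)-Y(z)$ vanishes at the midpoint $z_*$ of $I$, and $d'=\tilde\ell-\ell$. Computing the area between the graphs of $P$ and $P_*$ in two ways, and using (3.1),
$$\|P-P_*\|_1=\int_I|d|\,dz\le\int_I\operatorname{dist}(z,\partial I)\,|\ell-\tilde\ell|\,dz\le C\delta.\tag{4.2}$$
Next, $K(P_*)_x+g(P_*)=0$, while
$$\|K(P)_x+g(P)\|_1=\int_I|g\ell-\kappa|\,dz\le C\delta.$$
With (4.2), this gives $\|\partial_x(K(P)-K(P_*))\|_1\le C\delta$. Hence $\|P-P_*\|_\infty\le C\min(\delta,1)$, and
$$\|P-P_*\|_2^2\le C\min(\delta^2,\delta)\le C\Psi.$$

Finally, $\frac d{dt}\int_I(\Phi-\sigma t)\,dz=n\sigma\int_If\,dz$. Integrate in time, and use (3.6) together with (4.2) at times $0$ and $t$. This gives (4.1). ∎

*Proof of Theorem 1.* By reflection we may assume that the shock is a 2-shock. Take $x_0=-\infty$. For $k\ge1$ define $\Phi_0$ by
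$$\Phi_0(z_*)=0,\qquad -\Phi_0'=\min(\tilde\ell,k).$$
The curve $X$ does not depend on $k$. At $t=0$ we have $\psi(\ell/\tilde\ell)\le\log^+\tilde\ell\in L^1(I)$, so $\Psi(0)\to0$ as $k\to\infty$ by dominated convergence.

Proposition 4, Lemma 5 and (2.3) give
$$\mathcal L(t)+\int_0^t\mathcal D=\mathcal L(0)\le C\big(E_0+\Psi(0)\big),\qquad \int\eta\big(W|\tilde W(\cdot-X)\big)dx\le C\mathcal L(t).$$
By (4.1) and Cauchy–Schwarz,
$$|X(t)-\sigma t|\le C\big(\mathcal L(0)+\sqrt{(1+t)\mathcal L(0)}\big).$$
Let $k\to\infty$ and undo the scaling. ∎

**Remark (an exact contraction).** For a single shock, let $\Lambda(W)$ be the infimum of $\mathcal L$ over all $\Phi_0$. The construction can be restarted at any time, so $\Lambda(W(t))$ is nonincreasing. By Lemma 5 and the choice of $\Phi_0$ above, $\Lambda(W)$ is bounded above and below by constant multiples of $\inf_y\int\eta(W|\tilde W(\cdot-y))\,dx$. Thus $\Lambda$ replaces the $a$-contraction functional at every amplitude.

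## 5. Proof of Theorem 2

We treat the two half-lines separately. The fluxes at $x=0$ will cancel.

If the 2-wave is a shock, we use Section 3 with $x_0=0$ and $\Phi_0(z)=1+(z_*-z)/|I|$. Then $\Psi(0)\le C$ and $\Phi(t,z_*)=X_2(t)$.

### A rarefaction on the half-line

Suppose the 2-wave is a rarefaction. We smooth it by means of Burgers' equation, as in [MN2]. Let $\lambda(v)=\sqrt\gamma\,v^{-(\gamma+1)/2}$. Let $\omega$ solve $\omega_t+\omega\omega_x=0$, with datum $\omega_0$ equal to $\lambda(v_m)$ for $x\le0$, equal to $\lambda(v_+)$ for $x\ge1$, and satisfying $\omega_0'=c_0x^4(1-x)^4$ on $[0,1]$. Here $c_0\ge0$.

Let $\bar W=(\bar v,\bar u)$ be the state on the rarefaction curve with $\lambda(\bar v)=\omega$, and put $P=\bar v^{-\gamma}$. Then $\bar W$ solves the inviscid system, $\bar u_x\ge0$, and $\bar W=U_m$ for $x\le0$. Each level of $\bar W$ lies within distance $1$ of the same level of $\mathbf U_2$, so $\|\bar W-\mathbf U_2\|_2\le C$.

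Along characteristics,
$$\omega_x=\frac{\omega_0'}{1+t\omega_0'}\le\frac C{1+t},\qquad |\omega_{xx}|=\frac{|\omega_0''|}{(1+t\omega_0')^3}\le C\omega_x^{3/4}.$$
Also $\|\omega_{xx}\|_1=2\|\omega_x\|_\infty$, because $\omega_x$ is unimodal. Hence
$$\|P_x\|_\infty+\|K(P)_{xx}\|_1\le C(1+t)^{-1},\qquad \|P_{xx}\|_2\le C(1+t)^{-7/8}.\tag{5.1}$$

Let $p_\flat=\frac12\min(p_-,p_m,p_+)$ and $p_\sharp=2\max(p_-,p_m,p_+)$. Define
$$\Omega=\{p\notin[p_\flat,p_\sharp]\},\qquad w=\min\big(\max(p,p_\flat),p_\sharp\big)-P.$$
Writing $\eta=\eta(W|\bar W)$, we have $w^2\le C\eta$ everywhere. On $\Omega$ we have $|w|\ge p_\flat$ and $\eta\ge c(1+v)$. Set
$$\mathcal L=\frac1{p_m}\int_0^\infty\eta\,dx,\qquad \mathcal D=\int_0^\infty\big(w_x^2+\mathbf 1_\Omega\,\kappa(p)p_x^2\big)dx.$$

**Lemma 6.** *With $F$ as in Proposition 4, evaluated at $x=0$,*
$$\frac{d\mathcal L}{dt}+c\mathcal D\le F+C(1+t)^{-7/6}(1+\mathcal L).\tag{5.2}$$

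*Proof.* By (2.1) and the inviscid equations for $\bar W$,
$$\eta_t+\big[(p-P)(u-\bar u)\big]_x+(p-P)_xK(p)_x=-\bar u_x\big[p-P+\gamma\bar v^{-\gamma-1}(v-\bar v)\big].$$
The right side is nonpositive, since $v^{-\gamma}$ is convex.

Let $q=K(\min(p,p_\flat))-K(p_\flat)$. We claim that almost everywhere
$$(p-P)_xK(p)_x\ge c\big(w_x^2+\mathbf 1_\Omega\kappa(p)p_x^2\big)-CP_x^2w^2+K(P)_xw_x-P_xq_x.\tag{5.3}$$
Outside $\Omega$, the left side equals
$$\kappa(p)w_x^2+\big(\kappa(p)-\kappa(P)\big)P_xw_x+K(P)_xw_x,$$
and Young's inequality gives (5.3). On $\Omega$ we have $w_x=-P_x$ and $|w|\ge p_\flat$, so any term of size $P_x^2$ is absorbed by $CP_x^2w^2$. Where $p>p_\sharp$, the left side is at least $\frac12\kappa(p)p_x^2-\frac12\kappa(p_\sharp)P_x^2$. Where $p<p_\flat$, it equals $\kappa(p)p_x^2-P_xq_x$. This proves the claim.

Where $p<p_\flat$ we have $|q|\le C\log(p_\flat/p)$. Thus $q^2\le C(1+v)\mathbf 1_\Omega\le C\eta w^2$, and $\|q\|_2\le C\mathcal L^{1/2}\|w\|_\infty$, with norms taken on $(0,\infty)$.

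Integrate the last two terms of (5.3) by parts. There are no boundary terms, since $P_x$ vanishes at $x=0$ and for large $x$. By (5.1), their total is at most, in absolute value,
$$\begin{aligned}C(1+t)^{-7/8}(1+\mathcal L)^{1/2}\|w\|_\infty&\le C(1+t)^{-7/8}(1+\mathcal L)^{3/4}\|w_x\|_2^{1/2}\\&\le\tfrac c2\|w_x\|_2^2+C(1+t)^{-7/6}(1+\mathcal L).\end{aligned}$$
Finally, $\int P_x^2w^2\le C(1+t)^{-2}\mathcal L$. ∎

### Gluing the half-lines

Inequality (5.2) now holds on $x>0$ for either type of wave. By reflection it holds on $x<0$ with $-F$ in place of $F$.

From now on, $\bar W$ and $P$ denote the two references glued at $x=0$, and $\mathcal L$ and $\mathcal D$ denote the sums over both half-lines. By (2.3), $1+\mathcal L(0)\le CE_0$. Gronwall's lemma gives
$$\sup_{t<T_*}\mathcal L(t)+\int_0^{T_*}\mathcal D\,dt\le CE_0.\tag{5.4}$$

The values of $\mathbf U$ lie in a fixed compact subset of $(0,\infty)\times\mathbb R$. Indeed, a shock profile has $v\ge v_m$, and two rarefactions do not overlap. By Lemma 5, and since $\tilde W_i-\tilde U_i\in L^2$,
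$$\|\bar W-\mathbf U\|_2^2\le C(1+\mathcal L).$$
Moreover,
$$\|\mathbf U-R\|_2^2\le C\Big(1+\sum_{\rm shocks}|X_i-\sigma_it|\Big).$$
The estimates of Theorem 2 follow from these bounds, (2.3), (4.1), (5.4) and scaling.

### Two pressure bounds

Let $m(t)=\sup_xp(t,x)^n$. We claim that
$$m\le C(1+E_0\mathcal D),\tag{5.5}$$
$$\|p-P\|_\infty\le C(E_0\mathcal D)^{1/4}\quad\text{whenever } E_0\mathcal D\le c.\tag{5.6}$$

On a half-line with a shock, $\|\partial_x\xi^{n/2}\|_2^2\le C\mathcal D$, and the set $\{\xi^{n/2}>2\}$ has measure at most $CE_0$. Cauchy–Schwarz gives (5.5). The function $\min(\xi^{n/2},2)-1$ has squared $L^2$ norm at most $CE_0$, so interpolation gives (5.6).

On a half-line with a rarefaction, apply the first argument to $p^{n/2}$ on $\{p>p_\sharp\}$, and the second to $w$. Note that $\|w\|_\infty<p_\flat$ forces $w=p-P$.

### The physical velocity

Return to the variables with viscosity $\nu$, and let $\nu\to0$ with $E_0$ bounded. By (5.4) and (5.5),
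$$\int_0^Tm\,dt\le C\big(T+E_0^2/\nu\big).$$
Since $v$ is bounded in $L^1_{\rm loc}$, (2.2) gives $\nu K(p)\to0$ in $L^1_{\rm loc}$. Hence $h-u=\nu K(p)_x\to0$ in distributions.

By (5.4), the quantities $\nu\sqrt{\kappa(p)}\,\xi_x$, $\nu w_x$ and $\nu\mathbf 1_\Omega\sqrt{\kappa(p)}\,p_x$ have squared $L^2_{t,x}$ norms at most $C\nu E_0$ on their respective half-lines. Also $\|\nu P_x\|_{L^1_x}\le C\nu$. The entropy bound shows that $p$ and $1/p$ are bounded in measure. Therefore $\nu K(p)_x\to0$ locally in measure.

If $E_0\to0$, the estimate on $\int\eta(W|R)$ gives $(v,h)\to R$ in $L^1_{\rm loc}$. Theorem 2 follows. ∎

## 6. Proof of Theorem 3

We take $\nu=1$. Constants may now depend on the data.

### Step 1. Estimates on short time intervals

Fix $s<T_*$ and let $J=[s,s+2]\cap[0,T_*)$. By (5.4) and (5.5), $\int_Jm\,dt\le C$, uniformly in $s$. By (1.3), the shifts vary by at most $C$ on $J$.

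Let $U^\circ=(v^\circ,u^\circ)$ be the convolution of $\mathbf U(s,\cdot)$ with a fixed mollifier, and let $p^\circ=(v^\circ)^{-\gamma}$. The first two derivatives of $U^\circ$ are bounded in $L^1\cap L^\infty$, and $\|U^\circ-\mathbf U(t)\|_2\le C$ on $J$. By Theorem 2, $\int\eta(W|U^\circ)\le C$ on $J$.

Direct computation from (2.1) and (1.1) gives
$$\frac d{dt}\int\eta(W|U^\circ)+\int\kappa(p)p_x^2=-\int\big[u^\circ_x(p-p^\circ)+p^\circ_x(h-u^\circ)+p^\circ_{xx}K(p)\big],$$
$$\frac d{dt}\int\eta(U|U^\circ)+\int bu_x^2=-\int\big[u^\circ_x(p-p^\circ)+p^\circ_x(u-u^\circ)-bu_xu^\circ_x\big].$$
By (2.2), the first right side is at most $C(1+m)$. Hence
$$\int_J\!\int\kappa(p)p_x^2\,dx\,dt\le C.\tag{6.1}$$

The second right side is at most $\frac12\int bu_x^2+C\big(1+m+\int\eta(U|U^\circ)\big)$. Suppose that $\|K(p)_x(t_1)\|_2\le B$ for some $t_1\in J$. Since $K(p)_x=h-u$, Gronwall's lemma bounds the first two terms in
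$$\|K(p)_x(t)\|_2^2+\int_{t_1}^t\!\int bu_x^2+\sup_xp(t,x)\le C(B),\qquad t\in J,\ t\ge t_1.\tag{6.2}$$
The bound on the third term follows from the bound on the first, because $|\{p>p_\sharp\}|\le C$ and $K(+\infty)=+\infty$.

### Step 2. Global existence

Suppose $T_*<\infty$. Applying (6.2) finitely many times gives $v\ge c_1>0$ on $[0,T_*)$. To bound $v$ from above we use a one-sided estimate on $h_x$, following an idea of Burtea–Haspot [BH].

Since $K$ is concave, $\kappa(p)p_{xx}\ge K(p)_{xx}=h_x-v_t$. Let
$$G(v)=\int_{c_1}^v\gamma y^{\alpha-\gamma}dy.$$
Then $G'(v)=1/\kappa(p)$ and $0\le G(v)\le Cv$. Therefore
$$\partial_t\big(h_x-G(v)\big)=-p_{xx}-\frac{v_t}{\kappa(p)}\le-\frac{h_x}{\kappa(p)}\le-\frac{h_x-G(v)}{\kappa(p)}.$$
It follows that $h_x\le G(v)+\|h_x(0)\|_\infty$, and so
$$v_t-(bv_x)_x=h_x\le C(1+v).$$
The maximum principle bounds $v$ on $[0,T_*)$. This contradicts the continuation criterion, so $T_*=\infty$.

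### Step 3. Bounds uniform in time

Call $t$ *good* if $p_\flat\le p(t,\cdot)\le p_\sharp$. By (5.4) and (5.6), the set of times that are not good has finite measure.

For large $s$, (6.1) therefore provides a good time $t_1\in[s,s+1]$ with $\|K(p)_x(t_1)\|_2\le C$. By (6.2), for all large $t$,
$$\sup_xp(t,x)+\|K(p)_x(t)\|_2^2+\int_t^{t+1}\!\!\int bu_x^2\le C.$$
Now $K(p)_t=-bu_x$ and $b\le C$. Interpolation gives
$$\|K(p(t))-K(p(t'))\|_\infty\le C|t-t'|^{1/4}\qquad\text{for large } t,t' \text{ with }|t-t'|\le1.$$
The distance from $t$ to the set of good times tends to $0$ as $t\to\infty$. Hence $p\ge p_\flat/2$ for all large $t$. Thus $v$, $1/v$ and $\|v_x\|_2$ are bounded for all time.

Multiply the momentum equation by $-u_{xx}$ and interpolate $\|u_x\|_\infty$. This gives
$$\frac d{dt}\|u_x\|_2^2+c\|u_{xx}\|_2^2\le C\big(1+\|u_x\|_2^2\big).$$
Since $\int_t^{t+1}\|u_x\|_2^2\le C$, we conclude, using also Theorem 2, that
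$$\|U(t)-\mathbf U(t)\|_2+\|U_x(t)\|_2+\int_t^{t+1}\|U_t\|_2^2\le C\qquad(t\ge0).\tag{6.3}$$
In particular, $U$ is bounded and uniformly continuous on $[0,\infty)\times\mathbb R$.

### Step 4. Convergence

Let $t_k\to\infty$ and $x_k\in\mathbb R$. It suffices to show that $(U-\mathbf U)(t_k,x_k)\to0$ along a subsequence. By reflection, assume $x_k\ge0$. We pass to subsequences freely.

By (6.3), the translates $U(t_k+\cdot,x_k+\cdot)$ converge locally uniformly on $\mathbb R^2$ to some $U_\infty$, and their first derivatives converge weakly in $L^2_{\rm loc}$. So $U_\infty$ is a weak solution of (1.1). By (5.4), (5.6) and the boundedness of $p$,
$$\int_{t_k-T}^{t_k+T}\|p-P\|_\infty\,dt\to0\qquad\text{for every }T.\tag{6.4}$$
Hence the translates of $P$ converge to $p_\infty$.

*The function $v_\infty$ is a travelling wave.* Put $\sigma=\sigma_2$ if the 2-wave is a shock, and $\sigma=1$ otherwise. For a shock, (3.3) and (3.6) give
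$$\|P_t+\sigma P_x\|_{L^1(0,\infty)}=n\sigma\int_I|f|\,dz\le C\big(\mathcal D+\sqrt{\mathcal D}\big).$$
The integral of the right side over $[t_k-T,t_k+T]$ tends to $0$. For a rarefaction, $|P_t+\sigma P_x|\le C/(1+t)$ on $x>0$.

If $x_k\to\infty$, it follows that $(\partial_t+\sigma\partial_x)p_\infty=0$ on $\mathbb R^2$. If $x_k\to x_\infty<\infty$, this equation holds for $x>-x_\infty$. In that case $p_\infty=p_m$ on the line $x=-x_\infty$, by (6.4) and $P(t,0)=p_m$. So $p_\infty=p_m$ to the right of this line, and by the reflected argument also to its left. In both cases $v_\infty$ is a function of $x-\sigma t$.

*The limit of $\mathbf U$.* The shifts are Lipschitz, and $X_i(t)/t\to\sigma_i$ by Theorem 2. So the translates of $\mathbf U$ converge locally uniformly to some $\mathbf U_\infty$. Either $\mathbf U_\infty$ is constant, or
$$\mathbf U_\infty=\tilde U_2(x-X_\infty(t)),\qquad X_\infty(t)=\lim_k\big(X_2(t_k+t)-x_k\big).$$
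By (6.3) and Fatou's lemma, $U_\infty(t)-\mathbf U_\infty(t)\in L^2(\mathbb R)$. By uniform continuity, these two functions have the same limits as $x\to\pm\infty$. Those limits do not depend on $t$.

*Identification.* The mass equation gives $\partial_x(u_\infty+\sigma v_\infty)=0$. So $u_\infty+\sigma v_\infty$ is a constant, and $U_\infty$ is a travelling wave. The momentum equation integrates to the scalar autonomous equation
$$\sigma v_\infty^{-1-\alpha}v_\infty'=\text{const}-\sigma^2v_\infty-v_\infty^{-\gamma},$$
whose solutions are monotone.

If $\mathbf U_\infty$ is constant, the two end states of $U_\infty$ agree, so $U_\infty=\mathbf U_\infty$. Otherwise $U_\infty=\tilde U_2(x-\sigma t-y)$ for some $y$. Since $P(t,X_2(t))=z_*$, (6.4) gives $p_\infty(t,X_\infty(t))=z_*$. Hence $X_\infty(t)=\sigma t+y$, and again $U_\infty=\mathbf U_\infty$. Evaluating at $(0,0)$ proves the uniform convergence.

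In particular, $p(t,X_i(t))$ tends to the mean pressure of the $i$-shock, so $\dot X_i\to\sigma_i$ by (1.3). Finally, $\mathcal D\in L^1(0,\infty)$ implies $\int_0^t\sqrt{\mathcal D}=o(\sqrt t)$. By (4.1), $X_i(t)-\sigma_it=o(\sqrt t)$. ∎

## References

[BC] P. Blochas, J. Cheng, *Viscous destabilization for large shocks of conservation laws*, arXiv preprint, January 2025.

[BD] D. Bresch, B. Desjardins, *Existence of global weak solutions for a 2D viscous shallow water equations and convergence to the quasi-geostrophic model*, Comm. Math. Phys. 238 (2003).

[BH] C. Burtea, B. Haspot, *New effective pressure and existence of global strong solution for compressible Navier–Stokes equations with general viscosity coefficient in one dimension*, Nonlinearity 33 (2020).

[CDNP] P. Constantin, T. Drivas, H. Nguyen, F. Pasqualotto, *Compressible fluids and active potentials*, Ann. Inst. H. Poincaré C 37 (2020).

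[CKV] G. Chen, M.-J. Kang, A. Vasseur, *From Navier–Stokes to BV solutions of the barotropic Euler equations*, arXiv preprint, 2024.

[CP] G.-Q. Chen, M. Perepelitsa, *Vanishing viscosity limit of the Navier–Stokes equations to the Euler equations for compressible fluid flow*, Comm. Pure Appl. Math. 63 (2010).

[EEKO] S. Eo, N. Eun, M.-J. Kang, H. Oh, *Stability of Riemann shocks for isothermal Euler by inviscid limits of global-in-time large Navier–Stokes flows*, arXiv:2505.15078.

[GMWZ] O. Guès, G. Métivier, M. Williams, K. Zumbrun, *Navier–Stokes regularization of multidimensional Euler shocks*, Ann. Sci. École Norm. Sup. 39 (2006).

[HH] L. He, F. Huang, *Nonlinear stability of large amplitude viscous shock wave for general viscous gas*, J. Differential Equations 269 (2020).

[KV0] M.-J. Kang, A. Vasseur, *Criteria on contractions for entropic discontinuities of systems of conservation laws*, Arch. Ration. Mech. Anal. 222 (2016).

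[KV1] M.-J. Kang, A. Vasseur, *Contraction property for large perturbations of shocks of the barotropic Navier–Stokes system*, J. Eur. Math. Soc. 23 (2021).

[KV2] M.-J. Kang, A. Vasseur, *Uniqueness and stability of entropy shocks to the isentropic Euler system in a class of inviscid limits from a large family of Navier–Stokes systems*, Invent. Math. 224 (2021).

[KV3] M.-J. Kang, A. Vasseur, *Global smooth solutions for 1D barotropic Navier–Stokes equations with a large class of degenerate viscosities*, J. Nonlinear Sci. 30 (2020).

[KVW] M.-J. Kang, A. Vasseur, Y. Wang, *Time-asymptotic stability of composite waves of viscous shock and rarefaction for barotropic Navier–Stokes equations*, Adv. Math. 419 (2023).

[MN1] A. Matsumura, K. Nishihara, *On the stability of travelling wave solutions of a one-dimensional model system for compressible viscous gas*, Japan J. Appl. Math. 2 (1985).

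[MN2] A. Matsumura, K. Nishihara, *Global stability of the rarefaction wave of a one-dimensional model system for compressible viscous gas*, Comm. Math. Phys. 144 (1992).

[MW] A. Matsumura, Y. Wang, *Asymptotic stability of viscous shock wave for a one-dimensional isentropic model of viscous gas with density dependent viscosity*, Methods Appl. Anal. 17 (2010).

[MZ] C. Mascia, K. Zumbrun, *Stability of large-amplitude viscous shock profiles of hyperbolic-parabolic systems*, Arch. Ration. Mech. Anal. 172 (2004).

[T] L. Talamini, *Strong traces for solutions of 2×2 nonlinear hyperbolic systems*, arXiv:2606.23497.

[VWZ] A. Vasseur, Y. Wang, J. Zhang, *L²-contraction and asymptotic stability of large shock for scalar viscous conservation laws*, arXiv:2509.02965.

[VY] A. Vasseur, L. Yao, *Nonlinear stability of viscous shock wave to one-dimensional compressible isentropic Navier–Stokes equations with density dependent viscous coefficient*, Commun. Math. Sci. 14 (2016).

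[ZZ] L. Zhang, H. Zhao, *Stability of viscous shock waves of the compressible Navier–Stokes system with large initial perturbations*, arXiv:2611.29329.
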